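\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ep}{\epsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\C}{\mathcal C}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Piv}{Piv}
\DeclareMathOperator{\Inf}{Inf}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\title{The Lightning Model Does Not Percolate at Criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In the Lightning Model, the vertices of $\Z^d$ carry independent uniform potentials, and a path may step from $x$ to a neighbor $y$ when $\phi_y<\phi_x+\ep$. We prove that in every dimension $d\ge2$ there is almost surely no infinite path at the critical value of $\ep$. We also show that at every $\ep$, weak percolation is equivalent to strong percolation and to percolation in a slab. The model is directed and is not positively associated, so the correlation inequalities behind the recent proofs of $\theta(p_c)=0$ for Bernoulli percolation are unavailable. We replace them with a martingale estimate that loses a logarithm, and remove the logarithm by an induction on scales.
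\end{abstract}

\textit{2010 Mathematics Subject Classification}: 60K35, 82B43\medskip

\textit{Keywords:} percolation, directed graphs, critical point, continuity of the phase transition

\section{Introduction}

Give each vertex $x\in\Z^d$ an independent potential $\phi_x$, uniform on $[0,1]$, and fix $\ep\in[0,1]$. The directed nearest-neighbor edge $(x,y)$ is \emph{open} if $\phi_y<\phi_x+\ep$. This is the Lightning Model of Campbell, Deane and Quas \cite{CDQ}. It \emph{percolates weakly} if an infinite open path starts at $0$, and \emph{strongly} if the strongly connected component of $0$ is infinite. Let $\theta(\ep)$ be the probability of weak percolation, and let $\ep_c=\inf\{\ep:\theta(\ep)>0\}$. The arguments of \cite[Section 3]{CDQ} give $0<\ep_c<1$ for every $d\ge2$.

Our main result settles what happens at the transition.

\begin{theorem}\label{main}
For every $d\ge2$, $\theta(\ep_c)=0$.
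\end{theorem}

Since $\theta$ is a decreasing limit of continuous functions, it is therefore continuous at $\ep_c$. It is conjectured in \cite{CDQ} that weak percolation implies strong percolation. At $\ep_c$ this follows from Theorem \ref{main}, and the same proof covers the other parameters.

\begin{theorem}\label{equiv}
For $d\ge2$ and $\ep\in[0,1]$, the following are equivalent:
\begin{enumerate}
\item $\ep>\ep_c$;
\item weak percolation has positive probability;
\item strong percolation has positive probability;
\item for some $M$, the slab $\Z^2\times[-M,M]^{d-2}$ contains an infinite open path with positive probability.
\end{enumerate}
\end{theorem}

For Bernoulli percolation, the analogue of Theorem \ref{main} was open in intermediate dimensions until this year. Kozma and Nitzan \cite{KN} reduced it to the gluing inequality $\P(o\leftrightarrow b)\ge\P(o\leftrightarrow A)\min_{a\in A}\P(a\leftrightarrow b)$. Gluing inequalities of this kind were then proved in \cite{Led,OAI}; see \cite{BR,Gou,Jor} for expositions and \cite{JLS,Pei} for extensions. These arguments concern undirected clusters and use positive association, as does the planar criterion of \cite{Bal}. In the Lightning Model, consecutive edges $(x,y)$ and $(y,z)$ of a path are negatively correlated, since a high potential makes $y$ hard to enter and easy to leave. We do not use the Kozma--Nitzan inequality.

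Here is the idea of the proof. Let $F$ be the event that a cluster misses a target, and let $K$ be the set of vertices that reach the target. As the cluster is explored, the conditional probabilities of the events $F\cap\{a\in K\}$ are martingales. In Section \ref{sec:explore} we show that they share a single bounded budget of quadratic variation. So during most of the exploration they all hardly move, apart from a logarithm of the number of events. On the other hand, the martingale of $a$ drops to zero when the cluster reaches $a$. In Section \ref{sec:glue} we show that the cluster spreads out too much to follow a thin set of such drops. This lets us replace vertices by larger and larger cells, until the number of martingales is bounded. Section \ref{sec:switch} supplies a substitute for the square-root trick, and Section \ref{sec:proof} contains the renormalization.

Several ingredients are adapted from earlier work. The local modifications are in the style of Aizenman and Grimmett \cite{AG}, and the control of pivotal probabilities by a variance goes back to \cite{AKN}. Proposition \ref{low} follows \cite{DRT}; see \cite{HM} for related models with vertex types. Proposition \ref{sqrt} combines the quenched variance bound of \cite{AGMT} with the hypercontractive argument of \cite{Tal}. Lemma \ref{walk} uses entropy in the manner of \cite{Tao}. The steering and block arguments follow \cite{GM,KN}.

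\section{Preliminaries}

\subsection{Basic definitions}

Distances are taken in the supremum norm $|\cdot|$. We write $\Lambda_r(v)$ for the box of radius $r$ about $v$, $\Lambda_r=\Lambda_r(0)$, and $J^{+r}$ for the set of vertices within distance $r$ of $J$. Let $\theta_n(\ep)$ be the probability of an open path from $0$ to $\partial\Lambda_n$. The map $\phi\mapsto1-\phi$ preserves the measure and reverses all edges.

Set
\[
\delta=\min(\ep_c,1-\ep_c)/20,\quad \tau=1-\ep_c/2,\quad \varrho=\lceil1/\delta\rceil,\quad r_*=2\varrho+2 .
\]
Until the last proof we assume $|\ep-\ep_c|\le\delta$, so that $1-\ep+5\delta<\tau$. A vertex is \emph{high} if $\phi_v\ge1-\ep$, and \emph{top} if $\phi_v\ge\tau$. All edges out of a high vertex are open. Positive constants $c,C$ may change from line to line and are uniform in $\ep$.

\subsection{Basic results}

Let $\beta^-,\beta^+$ be $\delta$-Lipschitz functions on $\Z^d$ with $\beta^-+\delta\le\beta^+$, $\beta^-\le1-\delta$ and $\beta^+\ge\delta$. To \emph{clamp} $\phi$ on a set $X$ is to do the following at each $v\in X$. If $\phi_v<\beta^-_v$, give $v$ a new value in $(\beta_v^-,\beta_v^-+\delta)$. If $\phi_v>\beta_v^+$, give it a new value in $(\beta_v^+-\delta,\beta_v^+)$. When $\beta^+\equiv1$ we speak of \emph{raising $X$ to $\beta^-$}.

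\begin{lemma}\label{clamp}
Clamping on $X$ preserves every open edge with both ends in $X$.
\end{lemma}
\begin{proof}
The new values $\phi'$ lie between $\beta^-$ and $\beta^+$ on $X$. Let $(x,y)$ be open. If $y$ is raised, then $\phi_y'<\beta^-_x+2\delta\le\phi'_x+2\delta$. If $x$ is lowered, then $\phi_x'>\beta_y^+-2\delta\ge\phi_y'-2\delta$. Otherwise $\phi_y'\le\phi_y$ and $\phi'_x\ge\phi_x$.
\end{proof}

We will use the cones
\[
\beta_{h,r,J}(v)=h-\delta\,(\dist(v,J)-r)_+ .
\]
Raising to such a cone changes nothing at distance $r+\varrho$ or more from $J$. The \emph{bump} on $J^{+r}$ raises all vertices to $\beta_{1-\ep,r,J}$, with independent uniform new values. It preserves open edges, opens every edge inside $J^{+r}$, and neither creates nor alters top vertices. The bumped law has a density, bounded in terms of $|J|$ and $r$, with respect to the original one. This remains true if each $\phi_v$ is uniform on an interval $(a_v,1)$.

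\begin{lemma}\label{bessel}
Let $f$ be a bounded function of independent variables $\phi_v$. If each of the sets $N_i$ meets at most $m$ of the others, then $\sum_i\Var\E[f\mid\phi|_{N_i}]\le(m+1)\Var f$.
\end{lemma}
\begin{proof}
Split the sets into $m+1$ families of disjoint sets and use orthogonality.
\end{proof}

\section{Switches}\label{sec:switch}

Define the intervals
\[
I_0=(1-\ep_c-3\delta,\,1-\ep_c-2\delta),\qquad I_1=I_0+4\delta,\qquad I_2=(1-\delta,1).
\]
Between neighbors with potentials in $I_0\cup I_1\cup I_2$, all edges are open except those from $I_0$ to $I_2$.

Let $W=(W_v)$ be independent uniform variables, and let $\xi=(\xi_v)$ be independent Bernoulli$(p)$ bits. Call $v$ a \emph{switch} if $W_v\in I_0\cup I_1$ and all its neighbors have $W$-values in $I_0\cup I_1\cup I_2$. At a switch, let $\phi_v$ be the one of $W_v,W_v\pm4\delta$ that lies in $I_{\xi_v}$. Elsewhere let $\phi_v=W_v$.

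For $p=1/2$ this is the Lightning Model. The set of open edges is increasing in $\xi$, and the bits affect only edges leading to top vertices.

Fix a finite subgraph $G$ of the directed lattice and a set $S$ of its vertices. Let $\C$ be the set reachable from $S$ by open edges of $G$, and let $A$ be a decreasing event of $\C$. For a finite set $J$, let $\C_J^-$ and $\C_J^+$ be the corresponding sets when all edges of $G$ meeting $J$ are declared closed and open, respectively. Let $\Piv(J)$ be the event that $A$ holds for $\C_J^-$ but fails for $\C_J^+$. Write $\Inf_z(W)$ for the probability, given $W$, that $\xi_z$ is pivotal for $A$.

Obtain $W'$ from $W$ by independently doing one of three equally likely things at each site of $J^{+r_*}$: keep the value, resample it, or apply the involution that translates $I_0$ and $I_1$ onto each other. Then $W'$ has the law of $W$.

\begin{lemma}\label{ag}
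For $p\in[1/4,1/2]$, with $C$ depending only on $d$ and $|J|$,
\begin{enumerate}
\item[(a)] $\P(A\text{ holds for }\C_J^-)\le C\,\P(A)$;
\item[(b)] $\P(\Piv(J)\mid W)\le C\sum_{z\in J^{+1}}\E[\Inf_z(W')\mid W]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clamp $\C_J^-$ between $\inf I_0-\delta(\dist(\cdot,J)-2)_+$ and $\sup I_0+\delta(\dist(\cdot,J)-2)_+$. Raise its complement to $\beta_{1-\delta,\varrho+2,J}$. Call the result $\phi'$.

Consider an edge of $G$ from $x\in\C_J^-$ to $y\notin\C_J^-$. If $x$ was raised or $x\in J^{+2}$, then $\phi'_x<\sup I_0$ and $\phi'_y\in I_2$, so the edge is closed. Otherwise it was closed in $\phi$ and remains closed. By Lemma \ref{clamp}, the cluster of $S$ in $\phi'$ is exactly $\C_J^-$.

The vertices of $\C_J^-\cap J^{+1}$ are now switches with values in $I_0$. Moving them all to $I_1$ produces a cluster containing $\C_J^+$. Indeed, a path to a vertex of $\C_J^+\setminus\C_J^-$ last leaves $\C_J^-$ by an edge meeting $J$. That edge is now open, and so is the rest of the path. Thus on $\Piv(J)$, one of these switches is pivotal at some stage as they are moved one at a time.

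Given $(W,\xi)$, with probability at least $c$ the field $W'$ agrees on $J^{+r_*}$ with such a $\phi'$. Only the bits in $J^{+r_*}$ then need to be prescribed. Both claims follow.
\end{proof}

\subsection{Paths without top vertices}

\begin{proposition}\label{low}
There is $\delta_1\in(0,\delta]$ such that for $|\ep-\ep_c|\le\delta_1$, the probability of an open path from $0$ to $\partial\Lambda_n$ with no top vertex is at most $Ce^{-cn}$.
\end{proposition}
\begin{proof}
Write $\theta_n(\ep,p)$ for the connection probability with bias $p\in[1/4,1/2]$. Lemma \ref{ag} and Russo's formula give $\sum_v\P(\Piv(\Lambda_3(v)))\le C\partial_p\theta_n$.

The state of an edge $(x,y)$ changes between $\ep$ and $\ep+h$ with probability at most $Ch$, independently of $\Piv(\Lambda_3(x))$. Hence $\partial_\ep\theta_n\le C\partial_p\theta_n$. For small $\delta_1$, therefore,
\[
\theta_n(\ep_c+\delta_1,1/3)\le\theta_n(\ep_c-\delta_1,1/2)\longrightarrow0 .
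\]

For $1\le k\le n$, consider the algorithm that explores the vertices of $\Lambda_k$ having an open path to $\partial\Lambda_k$, and reveals everything if $0$ is among them. The probabilities of revealing a given pair $(W_v,\xi_v)$ sum over $k$ to at most $C\sum_{k<n}\theta_k$. The inequality of \cite{OSSS} bounds the variance of a Boolean function of independent variables by the sum of revealments times resampling influences. Since $1-\theta_n\ge c$, it gives
\[
\partial_p\theta_n\ge c\,n\theta_n\Big/\sum_{k<n}\theta_k .
\]
By \cite[Lemma 3.1]{DRT}, this differential inequality implies that there is $p_1\in[1/4,1/2]$ such that $\theta_n$ decays exponentially for $p<p_1$ and has a positive limit for $p>p_1$. At $\ep=\ep_c+\delta_1$ we must have $p_1\ge1/3$, so the decay holds at $p=1/4$. Open paths without top vertices do not depend on the bits, and they persist as $\ep$ increases.
\end{proof}

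From now on $|\ep-\ep_c|\le\delta_1$ and $p=1/2$.

\subsection{A square-root trick}

An \emph{orthant-face} of $\Lambda_\ell$ is an image of $\{\ell\}\times[0,\ell]^{d-1}$ under a symmetry of the cube. There are $f_d=d2^d$ of them.

\begin{proposition}\label{sqrt}
Suppose $\theta=\theta(\ep)>0$, and let $\Phi$ be an orthant-face of $\Lambda_\ell$. The probability that fewer than $\theta|\Lambda_s|/(2f_d)$ vertices of $\Lambda_s$ have an open path to $\Phi$ in $\Lambda_\ell$ tends to $0$ as $s\to\infty$, uniformly in $\ell\ge s$.
\end{proposition}
\begin{proof}
Reverse the edges, and let $A_\Phi$ be the event that fewer than this many vertices of $\Lambda_s$ are reachable from $\Phi$. Suppose $\P(A_\Phi)\ge p_0>0$ for pairs $s\le\ell$ with $s$ arbitrarily large. We show that, with probability bounded away from zero, fewer than $\theta|\Lambda_s|/2$ vertices of $\Lambda_s$ are reachable from $\partial\Lambda_\ell$. This contradicts the ergodic theorem.

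\emph{Making the influences small.} Fix $\gamma>0$. For $A=A_\Phi$, put
\[
\pi_v=\P(\Piv(\Lambda_2(v))\mid W),\qquad \Pi_v=\P(\Piv(\Lambda_{r_*+4}(v))\mid W).
\]
If $\E\Pi_v>\gamma$, delete all edges meeting $\Lambda_{r_*+5}(v)$ or one of its symmetric images. By Lemma \ref{ag}(b), this increases $\P(A_\Phi)$ by at least $c\gamma$. After at most $C/\gamma$ such steps we reach a symmetric graph $G$ in which $\E\Pi_v\le\gamma$ for every $v$. The deleted edges are those meeting a set $J$ with $|J|\le C/\gamma$. We now work in $G$.

\emph{A variance bound.} Let $X=\P(A_\Phi\mid W)$. The level-one inequality \cite[Section 5.4]{OD} says that
\begin{equation}\label{level1}
\sum_z\Inf_z(W)^2\le CX^2\log(e/X).
\end{equation}
With Lemma \ref{ag}(b), this gives $\sum_v\E\Pi_v^2\le C$.

Given $\lambda>0$, choose $t>0$ and a nondecreasing Lipschitz function $\psi$ such that $\psi=0$ on $[0,t]$, $\psi=1$ on $[p_0/2,1]$, and $\psi'(x)\le\lambda/(x\sqrt{\log(e/x)})$. This is possible because the last expression is not integrable at $0$. Let $f=\psi(X)$, and let $\mathrm{osc}_v$ be the oscillation of $f$ as $W_v$ varies.

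Call $v$ \emph{big} if $\Pi_v>t/4$; this does not depend on $W_v$. Then $\sum_v\P(v\text{ big})\le C/t^2$ and $\P(v\text{ big})\le4\gamma/t$.

If $v$ is not big, changing $W$ on $\Lambda_{r_*+2}(v)$ changes $X$ by at most $t/4$. So either $X<t/2$ and $\mathrm{osc}_v=0$, or such changes alter $X$ by at most a factor $2$. In the second case $\mathrm{osc}_v\le C\lambda\pi_v/(X\sqrt{\log(e/X)})$. Lemma \ref{ag}(b) and \eqref{level1}, applied at $W'$, now give
\[
\sum_v\E[\mathrm{osc}_v^2;\ v\text{ not big}]\le C\lambda^2 .
\]

Regard $f$ as a function of the binary digits of the $W_v$, and let $\partial_{v,i}f$ be its change when the $i$th digit of $W_v$ is flipped. As a function of $W_v$, $f$ is a step function with at most $C$ jumps. So, given the other sites, $\partial_{v,i}f\ne0$ with probability at most $C2^{-i}$. For every integer $k\ge1$, the Fourier expansion gives
\[
\Var f\le\frac1k\sum_{v,i}\|\partial_{v,i}f\|_2^2+\sum_{v,i}\|(\partial_{v,i}f)^{\le k}\|_2^2,
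\]
where $g^{\le k}$ is the part of $g$ of degree at most $k$. Split each derivative according to whether $v$ is big. To the big part apply the hypercontractive bound $\|g^{\le k}\|_2\le3^{k/2}\|g\|_{4/3}$ \cite[Chapter 9]{OD}. We obtain
\[
\Var f\le C\lambda^2+\frac{C}{kt^2}+C3^k\gamma^{1/2}t^{-5/2}.
\]

\emph{Conclusion.} Choose $\lambda$, then $k$, then $\gamma$, so that $\Var f\le p_0/(4f_d)$. Since $\P(f=1)\ge p_0/2$, we get $\P(X\le t)\le1/(2f_d)$. By symmetry, with probability at least $1/2$ we have $\P(A_\Phi\mid W)>t$ for all $\Phi$ at once. Harris's inequality for the bits gives $\P(\bigcap_\Phi A_\Phi)\ge t^{f_d}/2$ in $G$. On this event, fewer than $\theta|\Lambda_s|/2$ vertices of $\Lambda_s$ are reachable from $\partial\Lambda_\ell$. Lemma \ref{ag}(a) restores the deleted edges at a cost independent of $s$ and $\ell$.
\end{proof}

\section{Exploring a Cluster}\label{sec:explore}

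\subsection{States, phases and tasks}

\begin{definition}
A \emph{state} $\sigma$ consists of a finite set $V\subset\Z^d$, lower bounds $a_v\in[0,1)$ and \emph{offers} $o_v\in[0,1]$ for $v\in V$. Under $\P_\sigma$, the $\phi_v$ are independent and uniform on $(a_v,1)$.

A vertex is a \emph{seed} if $\phi_v<o_v$, and is \emph{pending} if $a_v<o_v$. The state is \emph{clean} if $o_v\ge\tau$ at every pending vertex, and \emph{settled} if $a_v\ge\tau$ at every pending vertex. A set is \emph{fresh} if it lies in $V$ and $a=o=0$ on it.
\end{definition}

\begin{definition}
The \emph{phase} with release set $D$ \emph{enters} the set $\C(D)$ of vertices reachable from seeds by open paths in $V$ with no top vertex outside $D$. It reveals their potentials and produces a state $\sigma(D)$ on $V\setminus\C(D)$. The new offer $o_v'$ is the maximum of $o_v$ and the numbers $\min(1,\phi_x+\ep)$ over entered neighbors $x$. The new lower bound is $\max(a_v,o'_v)$ if $v\in D$, and $\max(a_v,\min(o'_v,\tau))$ otherwise.
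\end{definition}

The state $\sigma(D)$ is settled and gives the conditional law of the remaining potentials. If $D\subset D'$, running the phase $D$ and then the phase $D'$ has the same result as running $D'$.

\begin{definition}
A \emph{task} is a triple of sets $(D_1,D_2,b)$. An open path in $V$ is \emph{admissible} if it consists of an initial part with no top vertex outside $D_1$, followed by a final part in $D_2$. Either part may be empty. Let $K$ be the set of vertices with an admissible path to $b$. Let $F$ be the event that no seed is in $K$, and put $\C=\C(D_1)$.

For a function $g$ with values in $[0,1]$, write
\[
Z_\sigma=\P_\sigma(F),\qquad Y_\sigma(g)=\E_\sigma[1_Fg(K)].
\]
For a finite set $Q$ we write $Y_\sigma(Q)$ when $g(K)=|K\cap Q|/|Q|$, and $Y_\sigma(v)$ when $Q=\{v\}$.
\end{definition}

On $F$, the sets $K$ and $\C$ are disjoint. After a phase with $D\subset D_1$ that does not enter $b$, the event $F$ is the failure event of the same task in the new state, and on $F$ the set $K$ is unchanged. If $b$ is entered, we set $Z$ and $Y$ equal to zero. Thus $Z$ and $Y(g)$ are martingales along successive phases. The second part of an admissible path is what will let us discard old territory in Section \ref{sec:proof}.

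Let $\mathcal B_u$ be the event that $F$ holds, but fails when all edges inside $(V\cap\Lambda_{r_*}(u))\setminus\C$ are declared open. For $D\subset D_1$, define
\[
\cost(D)=\E_\sigma(Z_{\sigma(D)}-Z_\sigma)^2+\E_\sigma\sum_{x\in\C(D)}\sum_{u\sim x}\P_{\sigma(D)}(\mathcal B_u)^2 .
\]

\begin{lemma}\label{cost}
\begin{enumerate}
\item[(a)] If a phase is run as successive phases with increasing release sets, the sum of their expected costs is at most its cost.
\item[(b)] If $D_2=\emptyset$, then $\cost(D)\le1-Z_\sigma$.
\item[(c)] In a settled state, for every set $X$,
\[
\sum_{u\in X}\P_\sigma(\mathcal B_u)^2\le C\Var_\sigma\P_\sigma\big(F\mid\phi\text{ on }X^{+(r_*+\varrho)}\big).
\]
In particular, every phase has cost at most $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) follows from orthogonality of martingale increments and Jensen's inequality. If $D_2=\emptyset$, no admissible path from a seed can leave $\C$, so $\mathcal B_u$ is empty and (b) follows.

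For (c), apply the bump on $\Lambda_{r_*}(u)$ to the vertices of $V$. It does not change the seeds, which are top. It maps both $F^c$ and $\mathcal B_u$ into $F^c$. If $h_u$ is its bounded local density, then $\P_\sigma(\mathcal B_u)\le-\mathrm{Cov}_\sigma(1_F,h_u)$. Apply the Cauchy--Schwarz inequality and Lemma \ref{bessel}.
\end{proof}

\subsection{The martingale estimate}

\begin{theorem}\label{freeze}
Let $\sigma$ be clean and $D\subset D_1$. For any functions $g_1,\dots,g_m$ with values in $[0,1]$,
\[
\E_\sigma\max_i\big(Y_{\sigma(D)}(g_i)-Y_\sigma(g_i)\big)^2\le C\log(2m)\cost(D).
\]
\end{theorem}

\begin{proof}
We run the phase one query at a time. Call an offer \emph{strong} if it is at least $1-\ep+\delta$, and \emph{weak} otherwise. Let $L=|\Lambda_{r_*}|$. Mark the directed edges \emph{fast} or \emph{slow} by independent fair coins, known from the start.

The pending offers, which are all strong, are delivered in round $1$. If $x$ is entered in round $k$, its offer $\min(1,\phi_x+\ep)$ to a neighbor is delivered in round $k+1$. The exception is a strong offer along a slow edge, which is delivered in round $k+L+1$. Within a round, deliveries occur in a fixed order, so a \emph{time} is a round together with a position in this order.

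When an offer $o$ reaches an unentered vertex $u$, put $\bar o=o$ if $u\in D$ and $\bar o=\min(o,\tau)$ otherwise. If $\bar o>a_u$, we make a \emph{query}. If $\phi_u<\bar o$, we enter $u$ and reveal $\phi_u$; otherwise we replace $a_u$ by $\bar o$. The final state is $\sigma(D)$.

Write $\Delta Z$ and $\Delta Y_i$ for the increments, at a query, of the conditional expectations of $1_F$ and $1_Fg_i(K)$. We will prove
\begin{equation}\label{sum}
\E\sum_{\text{queries}}\max_i(\Delta Y_i)^2\le C\cost(D).
\end{equation}
This suffices. For $p\ge2$, a martingale with values in $\ell^p$ satisfies $\E\|Y_{\rm end}-Y_0\|_p^2\le(p-1)\sum\E\|\Delta Y\|_p^2$ \cite{Pin}, and we take $p=2+\log m$.

\medskip\emph{Step 1: a single query.} Let $E_u$ be the event that $u\notin b$ and that, with $u$ removed from $V$, no seed and no neighbor of $u$ has an admissible path to $b$. This event does not involve $\phi_u$. On it, $F$ holds and $K$ does not depend on $\phi_u$. Put $A_u=F\setminus E_u$. If $u\in\C$ is high, then $A_u$ cannot occur.

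Condition on the history before a query at $u$. Let $q$ be the probability of $A_u$, let $\pi$ be the probability that $u$ is entered, and let $\pi^*$ be the probability that it is entered and high. The query does not change the contribution of $E_u$ to $Z$ or to $Y_i$. It changes the probability of $A_u$ to $q+\Delta Z$. Hence $|\Delta Y_i|\le q+|\Delta Z|$, and $\Delta Z=-q$ upon a high entry. It follows that
\begin{equation}\label{onequery}
\pi^*q^2\le\E(\Delta Z)^2,\qquad \E\max_i(\Delta Y_i)^2\le C\big(\E(\Delta Z)^2+\pi q^2\big).
\end{equation}
For the second inequality when $\pi\le1/2$, note that non-entry is a single outcome. By the martingale property, the increment there is $-\pi/(1-\pi)$ times the mean increment given entry.

For a strong offer, $\pi^*\ge\delta\pi$. So \eqref{sum} follows from
\begin{equation}\label{weak}
\E\sum_{\text{weak queries}}q^2\le C\cost(D).
\end{equation}
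Split $A_u$ into $A_u\cap\mathcal B_u$ and $A_u\setminus\mathcal B_u$. By Jensen's inequality, the contribution of the first part is controlled by the second term of the cost. We compare the other part with later queries for which $\pi^*$ is bounded below.

\medskip\emph{Step 2: a local modification.} Fix a time $t$, given by round $k+1$ and an edge $(x,u)$. Let $\omega$ be a configuration of potentials and marks in $A_u\setminus\mathcal B_u$ that makes a weak query at time $t$. Then $x$ was entered in round $k$.

Put $N=\Lambda_{r_*}(u)$. Let $k_0<k$ be the last round in which no vertex of $N$ is entered, counting round $0$ as such a round. Then $k-k_0\le L$. Call a vertex \emph{old} if it is entered by round $k_0$. Every weak offer from an old vertex of $N$ has been delivered by round $k_0$.

Form $\omega'$ as follows, where $\C$ always refers to $\omega$.
\begin{itemize}
\item Raise the vertices of $\C$ that are not old to $\beta_{1-2\ep+2\delta,\,1,\,\{u\}}$.
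\item Raise $V\setminus\C$ to $\beta_{1-\ep+3\delta,\,\varrho+1,\,\{u\}}$.
\item Make the edges out of the non-old vertices of $N\cap V$ fast, except those leading to $u$, which are made slow.
\end{itemize}
No top vertex is created or changed, and the two explorations agree through round $k_0$. We establish three properties.

(i) \emph{$\omega'\in A_u$, and only vertices of $\C$ are entered in $\omega'$.} A raised vertex of $\C$ has potential below $1-2\ep+3\delta$, while its neighbors outside $\C$ have potential at least $1-\ep+3\delta$. So every edge from $\C$ to its complement that is open in $\omega'$ is open in $\omega$. There are no new seeds. This proves the second assertion.

All new edges outside $\C$ lie in $N$. If $F$ failed in $\omega'$, the part of an admissible path after its last visit to $\C$ would therefore show that $\omega\in\mathcal B_u$. So $F$ holds in $\omega'$. Finally, in $\omega$ either $u\in b$, or a neighbor of $u$ has an admissible path to $b$ avoiding $u$. This path avoids $\C$, so it survives by Lemma \ref{clamp}.

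(ii) \emph{A vertex entered before time $t$ in $\omega$ is entered no later in $\omega'$. An offer to a vertex other than $u$, delivered before time $t$ in $\omega$, is delivered no later in $\omega'$ and is no smaller.} We use induction on time. The assertion about offers follows from the one about entries and the choice of marks. Suppose $v$ is entered after round $k_0$ and before time $t$, so $v\ne u$. If the successful offer comes from a non-old vertex, its edge is still open by Lemma \ref{clamp}. If it is an initial offer or comes from an old vertex, there is something to check only when $v$ is raised. In that case the offer is strong, by the choice of $k_0$, and so it exceeds the new potential of $v$.

(iii) \emph{In $\omega'$, there is a query at $u$ after time $t$ with $\pi^*\ge\delta/(2d+1)$.} Offers to $u$ from non-old vertices are now at least $1-\ep+2\delta$ and slow. They arrive no earlier than round $k_0+L+2\ge k+2$. By (ii), one such offer does come from $x$. The other offers to $u$ are as in $\omega$. Thus at time $t$, the vertex $u$ is unentered with $a_u<1-\ep+\delta$, and all its later offers are strong.

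If $u\in\C$, then $u$ is not high in either configuration. Its next query has $a_u<1-\ep$, and so $\pi^*\ge\delta$. If $u\notin\C$, it is never entered. Its lower bound then crosses $[1-\ep+\delta,1-\ep+2\delta]$ in at most $2d+1$ queries, and one of these will do.

\medskip\emph{Step 3: comparison.} The \emph{type} of $\omega$ records $k-k_0$, the old vertices of $N$, the set $\C\cap N$, and the set $I$ of raised vertices. There are boundedly many types. Fix one, and let $A^*$ be the event that $\omega$ is as in Step 2 and has this type.

Now define $\omega'$, for every $\omega$, by independently resampling the potentials on $I$ and the marks prescribed by this type. Then $\omega'$ has the law of $\omega$. The event $\Gamma$ that the resampled variables are as prescribed in Step 2 is independent of $\omega$ and has probability at least $c$.

Let $T$ be the first query at $u$ after time $t$ in $\omega'$ with $\pi^*\ge\delta/(2d+1)$, and let $q'_T$ be its value of $q$. Let $\mathcal H$ be generated by the history of $\omega$ before $t$ and that of $\omega'$ before $T$. Let $H\in\mathcal H$ be the event that:
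\begin{itemize}
\item $\omega$ makes a weak query at time $t$, and $T$ exists;
\item outside $I\cup\{u\}$, the second history contains all the information about potentials in the first;
\item in $\omega'$, some vertex of $N$ is entered in a round in $(k-L,k]$.
\end{itemize}
By (i)--(iii), $A^*\cap\Gamma\subset H\cap\{\omega'\in A_u\}$.

Given $\mathcal H$, the potentials are independent and uniform on the intervals allowed by both histories. On $H$, the first history therefore adds at most one condition on $\omega'$, namely a lower bound below $1-\ep+\delta$ at $u$. This condition has conditional probability at least $\ep-\delta$. So $\P(A^*\cap\Gamma\mid\mathcal H)\le C1_Hq_T'$, and Jensen's inequality gives
\[
\E\,\P(A^*\mid\text{history of $\omega$ before }t)^2\le C\,\E[1_H(q'_T)^2].
\]
For given $\omega'$ and $u$, the last condition in $H$ allows at most $L^2$ values of $k$. Summing over times and types, we obtain at most $C$ times the expected sum of $q^2$ over queries with $\pi^*\ge\delta/(2d+1)$. By \eqref{onequery}, this is at most $C\,\E(Z_{\sigma(D)}-Z_\sigma)^2$. This proves \eqref{weak}.
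\end{proof}

\section{Gluing}\label{sec:glue}

\subsection{A random walk made of open paths}

Let $t,w$ be positive integers. Condition on the existence of an open path from $0$ to $\partial\Lambda_{2wt}$. Choose uniformly one of the self-avoiding open paths that stop on first reaching this boundary. Take an independent uniform radius $r\in\{t,\dots,(w+1)t-1\}$. Let $P$ be the first vertex of the path with $|P|=r$, and let $e$ be the unit step by which $P$ is reached. Let $X$ be $P/t$ with each coordinate rounded toward zero. Finally, let $\zeta$ equal $X$ or $X-e$, with probability $1/2$ each.

The law of $\zeta$ has the symmetries of the cube, $|\zeta|\le w$, and $|t\zeta-P|<2t$. If $t=1$, then $\zeta$ lies on the path. With probability $1/d$ we have $e=\pm e_1$, and then the first coordinate of $X$ has absolute value uniform on $\{1,\dots,w\}$.

\begin{lemma}\label{walk}
There is $\alpha\in(0,1/4)$, depending only on $d$, with the following property. For all large $w$ and all $t$, there is $j\le(\log w)^{1-3\alpha}$ such that a sum $S_j$ of $j$ independent copies of $\zeta$ satisfies
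\[
\P(S_j=z)\ge c(jw)^{-d}\qquad\text{for all }|z|\le w.
\]
\end{lemma}
\begin{proof}
Write $S_m=(u,y)\in\Z\times\Z^{d-1}$, let $(u',y')$ be an independent copy, and let $H$ denote Shannon entropy. Both $(u+u',y+y')$ and $(u-u',y+y')$ have the law of $S_{2m}$. By submodularity,
\[
2H(S_{2m})\ge H(u,u',y+y')+H(y+y')\ge H(u)+H(S_m)+H(y).
\]
Han's inequality and symmetry give $H(y)\ge(1-1/d)H(S_m)$.

Condition on which of the $m$ steps have $\zeta=X$ and $e=\pm e_1$. This shows that $H(u)\ge(1-(1-\frac1{2d})^m)\log w$, which is at least $\log w-1$ once $m\ge C\log\log w$. For such $m$, the deficit $d_m=d\log w-H(S_m)$ therefore satisfies
\[
d_{2m}\le\Big(1-\frac1{2d}\Big)d_m+\frac12 .
\]
After about $\frac12\log_2\log w$ doublings, we reach $m\le(\log w)^{2/3}$ such that the relative entropy of $S_m$ with respect to the uniform law on $\Lambda_{mw}$ is at most $\Delta=(\log w)^{1-4\alpha}$. Here $\alpha<1/12$ is a sufficiently small constant. Restrict the law of $S_m$ to the points of mass at most $e^{2\Delta+2}w^{-d}$. By Markov's inequality, this gives a symmetric measure $\nu$ of total mass at least $1/2$.

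Let $\chi$ be the characteristic function of $\zeta$, which is real. We claim that
\begin{equation}\label{gap}
1-|\chi(\xi)|\ge c\min(1,w^2|\xi|^2)\qquad(\xi\in[-\pi,\pi]^d).
\end{equation}
We may assume $|\xi_1|=|\xi|$. For $\varsigma=\pm1$,
\[
1-\cos(a-b)\le2(1-\varsigma\cos a)+2(1-\varsigma\cos b).
\]
Take $\varsigma$ to be the sign of $\chi(\xi)$ and $a=\xi\cdot X$. For $b$, take first the same expression with the first coordinate $X_1$ of $X$ negated, and then $\xi\cdot(X-e)$. We find that $\E(1-\cos2\xi_1X_1)$ and $\E(1-\cos\xi\cdot e)$ are both at most $8(1-|\chi(\xi)|)$. The first bound proves \eqref{gap} for $|\xi_1|\le\pi/2$, and the second proves it otherwise.

Put $m'=\lceil C_0\Delta\rceil$ and $j=2m+2m'$. Then
\[
\P(S_j=z)\ge(2\pi)^{-d}\int\hat\nu(\xi)^2\chi(\xi)^{2m'}\cos(\xi\cdot z)\,d\xi .
\]
The integrand is nonnegative for $\|\xi\|_1\le1/w$, and at least $c$ for $\|\xi\|_1\le c/(jw)$. By \eqref{gap} and Parseval's identity, the region $\|\xi\|_1>1/w$ contributes at most $Ce^{2\Delta-cm'}w^{-d}$ in absolute value. This is negligible if $C_0$ is large.
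\end{proof}

\subsection{From vertices to cells}

Fix $\theta>0$ and a power of two $n$ with $\theta_n(\ep)\ge\theta$. For a power of two $s$, an \emph{$s$-cell} is a cube $sz+[0,s)^d$ with $z\in\Z^d$. Put
\[
R=n/s,\qquad \eta=\eta(R)=e^{-(\log R)^\alpha},\qquad \Xi=\Xi(R)=e^{(\log R)^{1-\alpha}} .
\]
As $R\to\infty$, every power of $\log R$ is $o(1/\eta)$, every power of $1/\eta$ is $o(\Xi)$, and $\Xi=R^{o(1)}$.

For an $s$-cell $Q$, let $Q^*=Q^{+\Xi s}$ and $Q^{**}=Q^{+(\Xi+1)s}$. Given a state and a task, call $Q$ \emph{regular} if $Q^*$ is fresh and
\[
\Var_\sigma\P_\sigma(F\mid\phi\text{ on }Q^*)\le1/\Xi .
\]
By Lemma \ref{bessel}, at most $C\Xi^{d+1}$ cells with $Q^*$ fresh fail to be regular.

\begin{proposition}\label{cells}
There is $R_0=R_0(d,\theta)$ such that the following holds for $\sqrt n\le s\le n/R_0$, every task, every settled state $\sigma$, and every $D\subset D_1$. Let $\T$ be a family of regular $s$-cells with $Q^*\subset D\cap\Lambda_n$ and $Y_\sigma(Q)\ge\eta$. Then
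\[
\P_\sigma(\C(D)\text{ meets a cell of }\T)\le\Xi\cost(D)+R^{-3}.
\]
\end{proposition}

The proof is by induction on $s$ and uses the following consequence of the statement at a given scale.

Let $\sigma$ be clean and $D\subset D_1$. Let $\T$ be a family of $s$-cells with $Q^{**}$ fresh and contained in $D\cap\Lambda_n$. Let $h:\Z^d\to\Z$ be $1$-Lipschitz, and put
\[
D[r]=D\cap\{h\le r\},\qquad \sigma_r=\sigma(D[r]).
\]
Call $r$ a \emph{hit} if $\C(D[r])$ contains a vertex $v$ with $h(v)=r$ lying in a cell of $\T$. For an integer $\ell\ge\Xi^{d+6}s$, let $H$ be the event that $[1,\ell]$ contains at least $\ell/\Xi$ hits.

\begin{lemma}\label{windows}
Suppose that $s\ge\sqrt n$, that $R$ is large, and that the conclusion of Proposition \ref{cells} holds at scale $s$. Then:
\begin{enumerate}
\item[(a)] The probability that $H$ occurs and $Y_{\sigma_r}(Q)\ge\eta$ for all $Q\in\T$ and $0\le r\le\ell$ is at most $3\cost(D)/\Xi+R^{-2}$.
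\item[(b)] If $y\in[\eta,1]$ and $Y_\sigma(Q)\ge2y$ for all $Q\in\T$, then
\[
\P_\sigma(H)\le Cy^{-2}\log R\,\cost(D)+R^{-2}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
By Proposition \ref{low}, except with probability $Cn^de^{-c\sqrt n}$, no set $Q^{**}$ with $Q\in\T$ contains an open path of diameter at least $s/2$ without top vertices. Outside this exceptional event, $Q^*$ is fresh in $\sigma_r$ whenever $h>r$ on $Q^{**}$.

Divide $(0,\ell]$ into at most $\lceil\Xi^3\rceil$ windows $(r_i,r_{i+1}]$ of length at most $\lceil\ell/\Xi^3\rceil$. Let $\T_i$ consist of the cells of $\T$ that are regular in $\sigma_{r_i}$ and satisfy $Y_{\sigma_{r_i}}(Q)\ge\eta$ and $Q^*\subset D[r_{i+1}]$.

On $H$, at least $\Xi^2/3$ windows contain at least $\ell/(2\Xi^4)\ge\Xi^{d+2}s/2$ hits each. In a window, at most $C\Xi^{d+1}s$ hits are within $2\Xi s$ of an endpoint or come from a cell that is not regular in $\sigma_{r_i}$. So on the event in (a), outside the exceptional event, at least $\Xi^2/3$ of the successive phases enter a cell of the corresponding $\T_i$. By Proposition \ref{cells} and Lemma \ref{cost}(a), the expected number of such phases is at most $\Xi\cost(D)+\lceil\Xi^3\rceil R^{-3}$. Markov's inequality proves (a).

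There are at most $(3R)^d$ cells in $\T$. By Theorem \ref{freeze} and Doob's inequality, the probability that some $Y_{\sigma_r}(Q)$ falls below $y$ is at most $Cy^{-2}\log R\,\cost(D)$. This gives (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{cells}]
Fix an even integer $\kappa$ with $\kappa^\alpha\ge8$. All comparisons below hold once $R\ge R_0$. There are two cases.
\begin{itemize}
\item If $R^{2\kappa}>\sqrt n$ (the \emph{base case}), put $s'=t=1$ and $t_0=0$. Here $\log n\le4\kappa\log R$.
\item Otherwise put $s'=n/R^\kappa$, $t=t_0=n/R^{3\kappa/2}$ and $s''=n/R^{2\kappa}$. By induction, Lemma \ref{windows} holds at scales $s'$ and $s''$. At both scales, its threshold $\eta(\cdot)$ is at most $\eta^8$.
\end{itemize}
Put $w=s/t$, so that $R\le w\le R^{4\kappa}$, and take $j$ from Lemma \ref{walk}.

We first record an estimate valid for any task with $D\subset D_1$. Suppose that $B\subset\bigcup_{Q\in\T}Q^{+(j+1)s}$, that $y\ge\eta^7$, and that $Y_\sigma(v)\ge2y$ for every $v\in B^{+t_0}$. Then
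\begin{equation}\label{star}
\P_\sigma(\C(D)\text{ meets }B)\le Cy^{-2}\log R\,\cost(D)+R^{-4}.
\end{equation}
In the base case this is Theorem \ref{freeze}, since $Y(v)$ is zero once $v$ is entered.

In the other case, apply Lemma \ref{windows}(b) to the $s''$-cells meeting $B^{+t/2}$, with $\ell=t/2$ and $h=\ell-\dist(\cdot,B)$. The seeds lie outside the fresh set $B^{+t}$. So if $\C(D)$ meets $B$, then every $r\in[1,\ell]$ is a hit: take the first vertex with $h=r$ on a path that reaches $B$.

\medskip\emph{Step 1: a chain of sets.} For $Q\in\T$, call an $s'$-cell $Q'\subset Q$ \emph{good} if $Y_\sigma(Q')\ge\eta/2$. At least a fraction $\eta/2$ of the $s'$-cells in $Q$ are good. Let $b_0(Q)$ be the set of points of $t\Z^d$ that lie in a good cell, at distance at least $s'/4$ from its complement. There are at least $c\eta w^d$ such points. For $1\le i\le j$, define
\[
b_i(Q)=\{x\in t\Z^d:\ \P(x+tS_i\in b_0(Q))\ge\eta^2i/j\}.
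\]
By Lemma \ref{walk}, $b_j(Q)\supset Q\cap t\Z^d$. Also $b_i(Q)\subset Q^{+is}$. For $0\le i<j$ and $x\in b_{i+1}(Q)$, conditioning on the first step gives
\[
\P(x+t\zeta\in b_i(Q))\ge\eta^2/j .
\]
Put $B_i(Q)=b_i(Q)^{+3(j-i+1)t_0}$ and $B_i=\bigcup_{Q\in\T}B_i(Q)$. Then $B_j$ contains every cell of $\T$, and $B_0(Q)$ lies in the good cells of $Q$.

Let $v\in B_{i+1}(Q)^{+t_0}$, and start the path in the definition of $\zeta$ at $v$. It runs in the fresh set $Q^*\subset D$. With probability at least $\theta\eta^2/j\ge\eta^3$,
\begin{equation}\label{step}
\text{the path exists and }v+P\in B_i(Q).
\end{equation}
In the base case, read $v+\zeta$ in place of $v+P$.

\medskip\emph{Step 2: moving down the chain.} Let $p_i=\P_\sigma(\C(D)\text{ meets }B_i)$, and consider the task $(D,\emptyset,B_i)$ for $1\le i<j$. Its failure probability is $1-p_i$, so its cost is at most $p_i$ by Lemma \ref{cost}(b). By \eqref{step}, it has $Y_\sigma(v)\ge\eta^3-p_i$ on $B_{i+1}^{+t_0}$. If $p_i\le\eta^3/2$, then \eqref{star} gives
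\begin{equation}\label{chain}
p_{i+1}\le\eta^{-7}p_i+R^{-4}.
\end{equation}
If $p_i>\eta^3/2$, this inequality is trivial.

\medskip\emph{Step 3: the last link.} Return to the given task. We claim that $Y_\sigma(v)\ge\eta^6$ for each $v\in B_1(Q)^{+t_0}$.

Suppose not. Let $\sigma^v$ be the clean state obtained by setting $o_v=1$. Its failure event is $F^v=F\cap\{v\notin K\}$, and $\P_\sigma(F\setminus F^v)=Y_\sigma(v)<\eta^6$. Hence $Y_{\sigma^v}(Q')\ge\eta/4$ for every good cell $Q'$.

From $\sigma^v$, run the phase with release set $D'=\Lambda_{3s}(v)$. As $\sigma$ is settled, only vertices reachable from $v$ are entered. By Proposition \ref{low}, they all lie in $\Lambda_{4s}(v)$, except with probability at most $1/n$. When they do, the phase is determined by the potentials on $Q^*$. Lemma \ref{cost}(c) and the regularity of $Q$ now give
\[
\cost(D')\le C\Var_\sigma\P_\sigma(F^v\mid\phi\text{ on }Q^*)+C/n\le C(\Xi^{-1}+\eta^6+n^{-1})\le C\eta^6 .
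\]

In the base case, \eqref{step} says that this phase enters a good vertex with probability at least $\eta^3$. Theorem \ref{freeze} bounds that probability by $C\eta^4\log R$, a contradiction.

In the other case, take $h=|\cdot-v|$ and $\ell=2s$. Use the good cells $Q'$ whose enlargements $(Q')^{**}$, at scale $s'$, lie in $D'\setminus\{v\}$. The radius in \eqref{step} is uniform on $s$ values. So with probability at least $\eta^3/2$, the path first reaches distance $r$ from $v$ inside a good cell for at least $\eta^3s/2$ radii $r$. All but at most $3\Xi(R^\kappa)s'$ of these radii are hits, which leaves more than $\ell/\Xi(R^\kappa)$ hits. Lemma \ref{windows}(b) at scale $s'$ bounds the probability of this by $C\eta^4\log R+R^{-4}$. This is again a contradiction, and the claim follows.

\medskip
By the claim and \eqref{star}, $p_1\le\eta^{-13}\cost(D)+R^{-4}$. Iterating \eqref{chain},
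\[
p_j\le\eta^{-7j}\big(\eta^{-13}\cost(D)+jR^{-4}\big)\le\Xi\cost(D)+R^{-3},
\]
because $j\log(1/\eta)\le C(\log R)^{1-2\alpha}$.
\end{proof}

\subsection{The gluing theorem}

\begin{theorem}\label{glue}
Given $\theta,\beta,\rho,\gamma>0$, every sufficiently large power of two $R$ has the following property. Let $n\ge R^2$ be a power of two with $\theta_n(\ep)\ge\theta$. Take a clean state $\sigma$, a task, and a set $B$ such that $B^{+\beta n}$ is fresh and contained in $D_1\cap\Lambda_n$. Suppose that
\[
\P_\sigma(|K\cap Q|<\rho|Q|)\le R^{-2d}\quad\text{for every $(n/R)$-cell }Q\subset B^{+\beta n}.
\]
Then $\P_\sigma(F\text{ and }\C\text{ meets }B)\le\gamma$.
\end{theorem}
\begin{proof}
Use Lemma \ref{windows}(a) with $D=D_1$, $\ell=\lfloor\beta n/2\rfloor$, $h=\ell-\dist(\cdot,B)$, and the cells meeting $B^{+\ell}$. If $\C$ meets $B$, every $r\in[1,\ell]$ is a hit.

Let $O$ be the event that $|K\cap Q|<\rho|Q|$ for one of these cells, so $\P_\sigma(O)\le3^dR^{-d}$. Let $O_r$ be its conditional probability after the phase $D[r]$. Then $Y_{\sigma_r}(Q)\ge\rho(Z_{\sigma_r}-O_r)$.

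By Doob's inequality, $\max_rO_r>\gamma/4$ has probability at most $CR^{-d}/\gamma$. By optional stopping, the probability that $F$ holds and $\min_rZ_{\sigma_r}<\gamma/2$ is at most $\gamma/2$. On the rest of $F$, we have $Y_{\sigma_r}(Q)\ge\rho\gamma/4\ge\eta(R)$ for all $r$ and $Q$. Since $\cost(D)\le C$, the probability in question is at most
\[
\gamma/2+CR^{-d}/\gamma+C/\Xi(R)+R^{-2}\le\gamma .\qedhere
\]
\end{proof}

The theorem also holds after any translation of the box and its cells. Note that $R$ does not depend on $n$ or on $\ep$.

\section{Proof of the Main Theorems}\label{sec:proof}

Let $M$ be a large power of two. For $y\in\Z^2\times\{0\}^{d-2}$, put
\[
\Delta_y=My+[-M/2,M/2)^d,\qquad B_y=\Lambda_{M/16}(My).
\]
Below, $e,e',e''$ denote directions in $\{\pm e_1,\pm e_2\}$. For $e'\ne-e$, the \emph{tube} $U(y,e,e')$ is the set of vertices within distance $M/4$ of the polygonal line through $M(y-2e)$, $My$ and $M(y+e')$.

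\begin{lemma}\label{tube}
Suppose $\theta=\theta(\ep)>0$, and fix a power of two $R$. Let $Q\subset B_{y-2e}^{+M/16}$ be an $(M/R)$-cell. The probability that fewer than $\theta|Q|/2$ vertices of $Q$ have an open path to $B_{y+e'}$ in $U(y,e,e')$ tends to $0$ as $M\to\infty$, uniformly in $Q$.
\end{lemma}
\begin{proof}
By the ergodic theorem and Markov's inequality, it suffices to prove the following, uniformly in $x\in B_{y-2e}^{+M/16}$: the probability that an infinite open path starts at $x$, but $x$ does not reach $B_{y+e'}$ in the tube, tends to $0$.

Put $\ell=2^{-10}M$. Starting from $c_0=x$, take steps of length $\ell$ parallel to the axes. First move by $2Me$, then by $Me'$, and then correct each coordinate until the last point $c_m$ is within $\ell$ of $M(y+e')$. The number $m$ of steps is bounded in terms of $d$. Put $t=\beta M$, where $\beta$ is a negative power of two so small that $(m+3)t\le\ell/5$.

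Let $G_0=\partial\Lambda_{2t}(x)$, regarded as having all half-widths $2t$. Let $G_{i+1}$ be the rectangle centered at $c_{i+1}$ whose half-widths are obtained from those of $G_i$ as follows. The half-width $g$ in the direction of the step becomes $g+t$, and each other half-width $g$ becomes $\max(g,\ell)+t$. All half-widths are at most $2\ell$. So $G_m\subset B_{y+e'}$, and each $G_i^{+(t+\ell)}$ lies in the tube. No $G_i^{+t}$ contains $x$, since during the first leg the half-width in direction $e$ stays below $\ell/5$.

For $z\in G_i^{+t}$, some orthant-face of $\Lambda_\ell(z)$ lies in $G_{i+1}$: take the face in the direction of the step, and the orthant pointing toward $c_i$.

Consider the state on the tube with $a\equiv0$ and a single nonzero offer $o_x=1$, and the task $(U(y,e,e'),\emptyset,G_{i+1})$. Apply Proposition \ref{sqrt} to the largest box $\Lambda_s(z)$ inside each cell. For any fixed large number of cells and all large $M$, this verifies the hypothesis of Theorem \ref{glue} with $n=M$, $B=G_i$ and $\rho=\theta/(4f_d)$. So the probability that $x$ reaches $G_i$ but not $G_{i+1}$ in the tube tends to $0$. Sum over $i$.
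\end{proof}

\begin{proposition}\label{open}
Suppose $|\ep-\ep_c|<\delta_1$ and $\theta(\ep)>0$. Then for all $\ep'$ in a neighborhood of $\ep$, statements 3 and 4 of Theorem \ref{equiv} hold at $\ep'$.
\end{proposition}
\begin{proof}
Fix a small constant $\mu>0$. Take $R$ from Theorem \ref{glue}, with $\theta=\rho=\theta(\ep)/2$, $\beta=1/16$ and $\gamma=\mu^2$. We may assume $R\ge64$ and $R^{-2d}\le\mu$. Choose $M\ge R^2$ so large that the probabilities in Lemma \ref{tube} are strictly less than $R^{-2d}$.

These bounds, and the bound $\theta_M>\theta(\ep)/2$, are finitely many strict inequalities for events in finite sets. They therefore persist for $\ep'$ near $\ep$. We work at such an $\ep'$.

\emph{The block process.} Its sites are the points $y\in3\Z^2$. Each site owns the cross $X_y$ formed by $\Delta_y$ and its four \emph{arms} $\Delta_{y+e}$. The crosses are disjoint. Put $D(y,e)=\Delta_{y-2e}\cup X_y$. A clean state on a subset of $D(y,e)$ is \emph{good} for $(y,e)$ if, for each $e'\ne-e$:
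\begin{itemize}
\item the arm $\Delta_{y+e'}$ is fresh;
\item with probability at least $1-\mu$, an open path in $V$ joins a seed to $B_{y+e'}$.
\end{itemize}
Start with the state on some $D(y_0,e)$ that has $a\equiv0$, offers $1$ on $B_{y_0-2e}$, and offers $0$ elsewhere. It is good by the choice of $M$. Declare $y_0$ and $y_0-3e$ claimed.

To \emph{process} a site $y$ with a good state for $(y,e)$, claim its unclaimed neighbors $y'=y+3e'$ and add their crosses to $V$ as fresh vertices. Run the phase with release set $D_1=D(y,e)$. Declare $y'$ good if the resulting state, restricted to $D(y',e')$, is good for $(y',e')$.

Good sites are processed one at a time, in the order of their discovery. The set $D(y',e')$ is not touched again until $y'$ is processed, so its state remains the true conditional law.

\emph{The probability that $y'$ is good.} The phase enters $B_{y+e'}$ with probability at least $1-\mu$. For $e''\ne-e'$, consider the task
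\[
\big(D_1,\ D(y',e'),\ B_{y'+e''}\big).
\]
The tube $U(y',e',e'')$ is fresh and lies in $D(y',e')$. So Theorem \ref{glue} applies with $n=M$ and $B=B_{y+e'}$, and gives
\[
\P(F\text{ and }\C\text{ meets }B_{y+e'})\le\mu^2 .
\]
By Markov's inequality, the probability that $\C$ meets $B_{y+e'}$ and the final value of $Z$ exceeds $\mu$ is at most $\mu$.

The three forward arms of $y'$ are at distance at least $M$ from $D_1$. By Proposition \ref{low}, if $M$ was chosen large enough, they remain fresh with probability at least $1-\mu$. In that case the targets have not been entered. Every remaining seed is a top vertex outside $D_1$, so an admissible path from it lies entirely in $D(y',e')$. Hence $y'$ is good with conditional probability at least $1-5\mu$.

Thus all of the at most three newly claimed sites are good with conditional probability at least $1-15\mu$. It follows that the good sites dominate the cluster of $y_0$ in independent site percolation with parameter $1-(15\mu)^{1/3}$, conditioned on $y_0$ being open. This remains true if we forbid any given set of sites from the outset. Choose $\mu$ so that this parameter is supercritical on a half-plane of $\Z^2$.

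For every good site $y'\ne y_0$, the state on $D(y',e')$ has a pending vertex. So an open path from $B_{y_0-2e}$, running in the territories claimed so far, comes within distance $1$ of $D(y',e')$. With positive probability there are infinitely many good sites. This proves statement 4.

\emph{Strong percolation.} Take $y_0=(0,3)$ and $e=e_2$, and forbid the sites $(3i,0)$ with $|i|\le N$. In the independent site percolation, each of $(0,\pm3)$ lies in an infinite cluster of its own half-plane with positive probability. The infinite cluster of the slit plane is unique. Hence $(0,-3)$ is good with probability at least some $c>0$ independent of $N$.

On that event, an open path starts in $\Lambda_{10M}$, goes around the slit, and returns to $\Lambda_{10M}$. After the bump on $\Lambda_{10M}$, the strongly connected component of $0$ has diameter at least $N$. The bump has bounded density, so this event has probability bounded below uniformly in $N$. Letting $N\to\infty$ proves statement 3.
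\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{equiv}]
If $\theta(\ep_c)>0$, Proposition \ref{open} gives percolation at some $\ep'<\ep_c$. This contradicts the definition of $\ep_c$, and proves Theorem \ref{main}.

In particular, statements 1 and 2 of Theorem \ref{equiv} are equivalent. Each of statements 3 and 4 implies statement 2. Conversely, Proposition \ref{open} gives statements 3 and 4 for $\ep_c<\ep<\ep_c+\delta_1$. They hold for all larger $\ep$ by monotonicity.
\end{proof}

\section{Open Problems}

Our argument is qualitative, and it suggests two questions.
\begin{enumerate}
\item Does $\theta_n(\ep_c)$ decay like a power of $n$?
\item Sections \ref{sec:glue} and \ref{sec:proof} use few properties of the model beyond its symmetries and the results of Sections \ref{sec:switch} and \ref{sec:explore}. Those two sections rest on the clamping in Lemma \ref{clamp}. Which other directed graphs, defined by a local symmetric rule from independent variables, satisfy Theorem \ref{freeze}?
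\end{enumerate}

\end{document}
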